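\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheoremstyle{slanted}{1em}{1em}{\itshape}{}{\bfseries}{. ---}{0.5em}{}
\newtheoremstyle{upright}{1em}{1em}{}{}{\bfseries}{. ---}{0.5em}%
  {\thmnumber{#2}\thmnote{. #3}}
\theoremstyle{slanted}
\newtheorem{IntroTheorem}{Theorem}
\renewcommand{\theIntroTheorem}{\Alph{IntroTheorem}}
\theoremstyle{upright}
\newtheorem{Par}[subsection]{}
\swapnumbers
\theoremstyle{slanted}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newcommand{\PP}{\mathbf{P}}
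\newcommand{\AAA}{\mathbf{A}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ks}{k^{\mathrm{s}}}
\newcommand{\kb}{\bar{k}}
\newcommand{\parref}[1]{\textbf{\ref{#1}}}

\title{Conic bundles in characteristic two and their rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is an old question whether a conic bundle over the projective line is
unirational as soon as it has a rational point. I show that the answer is yes
over every field of characteristic \(2\), whatever the number of singular
fibres, and that the parameterization may be taken separable. Over a global
field of characteristic \(2\), such a surface moreover satisfies weak
approximation away from finitely many places, and the \(R\)-equivalence class of
each rational point is dense in the product of its local classes. The
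unirationality theorem extends to Severi--Brauer fibrations of \(p\)-power index
over projective spaces in any characteristic \(p>0\). The required rational
curves come from additive polynomials whose roots form a prescribed Galois
module.
\end{abstract}
\maketitle

\section*{Introduction}
A \emph{conic bundle} over a field \(k\) is a smooth projective surface \(X\)
with a morphism \(\pi\colon X\to\PP^1\) whose fibres are plane conics, the
generic one being smooth. Over the affine line, it is given by an equation
\[
\sum\nolimits_{0\leq i\leq j\leq 2} a_{ij}(t)\,x_ix_j=0
\qquad\text{with}\; a_{ij}\in k[t].
\]
These surfaces become rational over \(\kb\). Together with del Pezzo surfaces,
they account for all geometrically rational surfaces with a rational point, up to
birational equivalence \cite{Iskovskikh}. Their complexity is measured by the
number \(\delta\) of singular geometric fibres.

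A question going back to Iskovskikh asks whether \(X\) is \emph{unirational}, that
is, dominated over \(k\) by a projective space, whenever \(X(k)\neq\varnothing\).
In characteristic other than \(2\), this is known when \(\delta\leq 7\): see
\cite{KM}. For unrestricted \(\delta\), the known results require either special
singular fibres or a special field, such as a local field. To my knowledge, there
has been no global field over which one rational point is known to force Zariski
density of the rational points on every conic bundle. The first result settles the
question in characteristic \(2\):

\begin{IntroTheorem}\label{theorem-unirational}
Let \(X\) be a conic bundle over an arbitrary field \(k\) of characteristic
\(2\). If \(X(k)\neq\varnothing\), then \(X\) is separably unirational over
\(k\). If \(k\) is infinite and \(\pi\) is smooth at some rational point, then
there is a separable dominant map \(\PP^2\dashrightarrow X\) of degree dividing
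\(2^\delta\).
\end{IntroTheorem}

This combines \parref{uni-proof} and \parref{uni-surfaces}. The difficulty lies
with imperfect fields. When \(k\) is perfect, it is classical that the
substitution \(t=s^2\) splits every conic over \(k(t)\), and this gives an
inseparable parameterization. Over a field such as \(\FF_2(a)\), however, a
nonsplit fibre over a nonsquare \(\theta\in k\) survives every such substitution.

To describe the proof, recall that each singular fibre determines a quadratic
extension, over which its two lines are defined. One seeks a cover
\(\PP^1\to\PP^1\) all of whose points above the singular fibres have residue
fields containing these extensions. A double cover takes care of one fibre, but a
compositum of many double covers usually has large genus. In characteristic
\(2\), the additive group contains arbitrarily large elementary abelian
\(2\)-groups, and these may be chosen with any permutation action of the Galois
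group. A single substitution \(t=L(s)+\kappa\), with \(L\) an additive polynomial,
then treats all the fibres at once: see \parref{affine-main}.

The construction has enough freedom to control the resulting points at finitely
many places. Below, two rational points are \emph{\(R\)-equivalent} if they are
joined by a chain of maps from \(\PP^1\), all defined over the field in question.

\begin{IntroTheorem}\label{theorem-approximation}
Let \(X\) be a conic bundle over a global field \(k\) of characteristic \(2\), and
let \(x\in X(k)\). Then the \(R\)-equivalence class of \(x\) in \(X(k)\) is dense in
the product, over all places \(v\), of its \(R\)-equivalence classes in
\(X(k_v)\). In particular,
\begin{enumerate}
\item the closure of \(X(k)\) in \(\prod_v X(k_v)\) is open; and
\item \(X(k)\) is dense in \(\prod_{v\notin S_0}X(k_v)\) for some finite set of
places \(S_0\).
\end{enumerate}
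\end{IntroTheorem}

This is proved in \parref{approx-proof}. Property (ii) is \emph{weak weak
approximation}. Both (i) and (ii) are predicted by the function field form of the
conjecture of Colliot-Th\'el\`ene and Sansuc that \(X(k)\) is dense in the
Brauer--Manin set.

What matters in Theorem \parref{theorem-unirational} is that the order of the
Brauer class of the generic fibre is a power of the characteristic. The general
statement is as follows:

\begin{IntroTheorem}\label{theorem-severi-brauer}
Let \(X\) be a smooth integral variety over a field \(k\) of characteristic
\(p>0\), and let \(\pi\colon X\to\PP^n\), with \(n\geq 1\), be a morphism such that
\begin{enumerate}
\item the generic fibre is a Severi--Brauer variety whose index is a power of
\(p\); and
\item the image of the smooth locus of \(\pi\) contains every point of
codimension \(1\).
\end{enumerate}
If \(X(k)\neq\varnothing\), then \(X\) is separably unirational over \(k\).
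\end{IntroTheorem}

For instance, over an algebraically closed field of characteristic \(2\), every
smooth threefold fibred in conics over \(\PP^2\), with smooth generic fibre and
only finitely many double lines, is separably unirational. Over the complex
numbers, such threefolds are expected to fail to be unirational when the
discriminant has large degree: see \cite{DJR}.

The method has clear limits. It says nothing about conic bundles in
characteristic other than \(2\), nor about del Pezzo surfaces of degree \(1\) or
\(2\) and Picard rank \(1\). It also starts from a rational point, so it does not
address the Hasse principle.

\medskip
\noindent\textbf{Relations with other works. --- }
The case \(\delta\leq 7\) in characteristic other than \(2\) is the work of Segre,
Iskovskikh, Manin, and Koll\'ar--Mella; \cite{KM} recounts the history. With no
bound on \(\delta\), unirationality was proved over local and other large fields by
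Yanchevski\u{\i} and Koll\'ar \cite{Yan85,Yan92,Kollar:Local}, over finite fields
large relative to \(\delta\) by Mestre \cite{Mestre}, and over quasi-finite fields,
when the nonsplit fibres lie over rational points, by Boughattas
\cite{Boughattas}. The strategy of killing the residues of a Brauer class by a
change of variable is that of Yanchevski\u{\i} and Mestre. The ingredients of
\S\parref{section-affine}, namely the additive polynomials of \cite{Ore} and the
additive Hilbert 90, are classical; the new point is their use to prescribe many
fibres of one cover of genus \(0\). Over \(\QQ\), approximation theorems for
unbounded \(\delta\) are known under Schinzel's hypothesis, starting with
\cite{CTS}, or under restrictions on the fields of definition of the singular
fibres, as in \cite{BMS,AW}. Theorem \parref{theorem-approximation} relies on the
results of Koll\'ar and Koll\'ar--Szab\'o over local fields, which are stated in
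\parref{approx-cited}.

\medskip
\noindent\textbf{Outline. --- }
Polynomials with prescribed fibres are constructed in \S\parref{section-affine},
and are applied to Brauer classes over \(k(t)\) in \S\parref{section-brauer}.
Theorems \parref{theorem-unirational} and \parref{theorem-severi-brauer} are
deduced in \S\parref{section-uni}, and Theorem \parref{theorem-approximation} in
\S\parref{section-approx}.

\section{Affine polynomials}\label{section-affine}
The aim of this Section is to construct covers of the affine line by itself whose
fibres split a given collection of characters of order \(p\). The construction is
\parref{affine-main}, and \parref{affine-local} refines it over global fields.

In all that follows, \(k\) is a field of characteristic \(p>0\), with separable and
algebraic closures \(\ks\subseteq\kb\). Set \(\Gamma:=\Aut(\kb/k)=\Gal(\ks/k)\). For a
closed subgroup \(H\subseteq\Gamma\) and a point \(\theta\in\PP^1(\kb)\), the stabilizer
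of \(\theta\) in \(H\) is denoted \(H_\theta\). Characters and cochains are continuous.

\begin{Par}[Permutation modules]\label{affine-shapiro}
Let \(Z\subset\kb\) be a finite \(\Gamma\)-stable set. Let \(\FF_p[Z]\) be the
permutation module with basis \(Z\), and let
\(\varepsilon_\theta\colon\FF_p[Z]\to\FF_p\) be its coordinates. A family of characters
\(\chi_\theta\colon H_\theta\to\FF_p\), indexed by \(\theta\in Z\), is called
\emph{equivariant} if \(\chi_{g\theta}(ghg^{-1})=\chi_\theta(h)\) for all \(g\in H\) and
\(h\in H_\theta\). Shapiro's Lemma, applied to each \(H\)-orbit in \(Z\), says that
\[
\HH^1(H,\FF_p[Z])\to\prod\nolimits_{\theta\in Z}\Hom(H_\theta,\FF_p),
\qquad
\xi\mapsto(\varepsilon_\theta\circ\xi|_{H_\theta})_{\theta\in Z},
\]
is an isomorphism onto the group of equivariant families.
\end{Par}

\begin{Lemma}\label{affine-embed}
If \(k\) is infinite, then there is an injection of \(\Gamma\)-modules
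\(\FF_p[Z]\to\ks\).
\end{Lemma}

\begin{proof}
Let \(B\) be the \(k\)-vector space of \(\Gamma\)-equivariant maps
\(\nu\colon Z\to\ks\). Galois descent gives \(B\otimes_k\ks=(\ks)^Z\). Hence, for each
of the finitely many nonzero \(a\in\FF_p[Z]\), the \(k\)-linear map
\[
B\to\ks,\qquad \nu\mapsto\sum\nolimits_{\theta\in Z}\varepsilon_\theta(a)\,\nu(\theta),
\]
is nonzero. As \(k\) is infinite, some \(\nu\) lies in none of the kernels. Its
\(\FF_p\)-linear extension is the required injection.
\end{proof}

\begin{Par}[Additive polynomials]\label{affine-additive}
Assume that \(k\) is infinite, and use \parref{affine-embed} to identify
\(\FF_p[Z]\) with a subgroup \(N\subset\ks\). Choose any \(\lambda\in k^\times\) and set
\[
L(s):=\lambda\prod\nolimits_{n\in N}(s-n).
\]
Since \(N\) is a \(\Gamma\)-stable subgroup of \(\ks\), this is a separable polynomial in
\(k[s]\) of degree \(p^{\#Z}\), and it is additive: \(L(s+s')=L(s)+L(s')\). In
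particular, its derivative is a nonzero constant. A polynomial of the form
\(L+\kappa\), with \(\kappa\in k\), will be called \emph{affine}.

Suppose that \(a\in\kb\) is fixed by a closed subgroup \(H\subseteq\Gamma\), and choose
\(b\in\kb\) with \(L(b)=a\). The cocycle \(g\mapsto gb-b\) defines a class
\[
[a]\in\HH^1(H,N).
\]
This class is independent of \(b\), is additive in \(a\), and vanishes exactly when
\(b\) can be chosen to be fixed by \(H\). The sequence
\(0\to N\to\ks\xrightarrow{L}\ks\to 0\) is exact and \(\HH^1(\Gamma,\ks)=0\), so
\emph{every class in \(\HH^1(\Gamma,N)\) is of the form \([\kappa]\) with \(\kappa\in k\)}.
\end{Par}

The constant term therefore suffices to adjust all the fibres over \(Z\)
simultaneously:

\begin{Proposition}\label{affine-main}
Assume that \(k\) is infinite, and let
\((\chi_\theta\colon\Gamma_\theta\to\FF_p)_{\theta\in Z}\) be an equivariant family. Then
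there is an affine polynomial \(\varphi\in k[s]\) of degree \(p^{\#Z}\) such that
\[
\chi_\theta|_{\Gamma_\sigma}=0
\quad\text{for all}\;\theta\in Z\;\text{and all}\;\sigma\in\kb\;\text{with}\;
\varphi(\sigma)=\theta.
\]
\end{Proposition}

\begin{proof}
Take \(L\) as in \parref{affine-additive}. Each \(\theta\in Z\) has a class
\([\theta]\in\HH^1(\Gamma_\theta,N)\), and the characters
\(\eta_\theta:=\varepsilon_\theta\circ[\theta]\) form an equivariant family. By
\parref{affine-shapiro} and \parref{affine-additive}, there exists \(\kappa\in k\) such
that
\[
\varepsilon_\theta\circ[\kappa]|_{\Gamma_\theta}=\eta_\theta-\chi_\theta
\quad\text{for every}\;\theta\in Z.
\]
Set \(\varphi:=L+\kappa\). If \(\varphi(\sigma)=\theta\), then \(L(\sigma)=\theta-\kappa\), so
\(g\mapsto g\sigma-\sigma\) represents \([\theta]-[\kappa]\) on \(\Gamma_\theta\). Applying
\(\varepsilon_\theta\) gives
\[
\chi_\theta(g)=\varepsilon_\theta(g\sigma-\sigma)\quad\text{for all}\;g\in\Gamma_\theta,
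\]
and the right side vanishes on the subgroup \(\Gamma_\sigma\).
\end{proof}

\begin{Par}[Example]\label{affine-example}
Let \(p=2\), and suppose that \(Z=\{\theta_1,\ldots,\theta_\delta\}\subset k\) and that
\(k\supset\FF_q\), where \(q:=2^\delta\). Let the \(i\)-th character correspond to the
equation \(z^2+z=r_i\). Choose bases \((e_i)\) and \((e_i^*)\) of \(\FF_q\) which are dual
under the trace to \(\FF_2\). Then one may take
\[
\varphi(s)=s^q+s+\sum\nolimits_{i=1}^{\delta}e_i^*
\sum\nolimits_{j=0}^{\delta-1}(r_i+e_i\theta_i)^{2^j}.
\]
Indeed, modulo elements of the form \(z^2+z\) with \(z\in k[s]\), one has
\(e_i(\varphi(s)+\theta_i)\equiv r_i\).
\end{Par}

When \(k\) is a global field, fix for each place \(v\) an embedding of \(\kb\) into an
algebraic closure \(\kb_v\) of the completion \(k_v\), and let \(D^v\subseteq\Gamma\) be
the image of \(\Aut(\kb_v/k_v)\).

\begin{Proposition}\label{affine-local}
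In the setting of \parref{affine-main}, assume that \(k\) is a global field. Let \(S\)
be a finite set of places such that \(\chi_\theta\) vanishes on \(D^v_\theta\) for all
\(v\in S\) and \(\theta\in Z\). Then \(\varphi\) may be chosen to have a root in \(k_v\) for
every \(v\in S\).
\end{Proposition}

\begin{proof}
Write \(L=\lambda L_1\) with \(L_1\) monic. Since \(L_1(0)=0\) and \(L_1'(0)\neq0\), the
set \(L_1(k_v(\theta))\) contains a neighbourhood of \(0\) in the local field
\(k_v(\theta)\). Choose \(\lambda\in k^\times\) so large at each \(v\in S\) that
\(\theta/\lambda\) lies in this neighbourhood for every \(\theta\in Z\). Then
\(L(b)=\theta\) has a solution in \(k_v(\theta)\). This solution lies in \(\kb\) and is
fixed by \(D^v_\theta\), so \(\eta_\theta\) vanishes on \(D^v_\theta\).

Now choose \(\kappa\) as in the proof of \parref{affine-main}. Each
\(\eta_\theta-\chi_\theta\) vanishes on \(D^v_\theta\), so \parref{affine-shapiro} with
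\(H=D^v\) shows that \([\kappa]\) restricts to zero on \(D^v\). Thus \(L(b)=\kappa\) has a
solution \(b\) fixed by \(D^v\). Being separable over \(k\), it lies in \(k_v\), and
\(\varphi(-b)=0\).
\end{proof}

\section{Tame Brauer classes}\label{section-brauer}
The polynomials just constructed are used here to split \(p\)-primary Brauer classes
over \(k(t)\): see \parref{brauer-split}. Residues of \(p\)-torsion classes need some
care over imperfect fields, so the required form of Faddeev's sequence is recalled
first.

\begin{Par}[Residues]\label{brauer-residues}
Call a class \(\alpha\in\Br k(t)\) \emph{tame} if it is split by \(\ks(t)\). The tame
classes form the group \(\HH^2(\Gamma,\ks(t)^\times)\). The closed points of
\(\PP^1_{\ks}\) correspond bijectively to the elements \(\theta\in\PP^1(\kb)\), and the
normalized valuation \(\ord_\theta\colon\ks(t)^\times\to\ZZ\) is invariant under
\(\Gamma_\theta\). Restricting a tame class \(\alpha\) to \(\Gamma_\theta\) and applying
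\(\ord_\theta\) gives its \emph{residue}
\[
\partial_\theta\alpha\in\HH^2(\Gamma_\theta,\ZZ)=\Hom(\Gamma_\theta,\QQ/\ZZ).
\]
The residues form an equivariant family, and all but finitely many are zero.

Let \(F\) be the completion of \(k(t)\) at the point below \(\theta\). Its maximal
unramified extension is the compositum \(F\ks\), with Galois group \(\Gamma_\theta\), and
\(\partial_\theta\alpha\) is the Witt residue of \(\alpha_F\): see
\cite[Chapter XII, \S3]{Serre}. In particular, \(\partial_\theta\alpha=0\) if
\(\alpha_F=0\), or more generally if \(\alpha_F\) comes from an Azumaya algebra over the
valuation ring of \(F\). Say that \(\alpha\) \emph{vanishes at infinity} if it is split by
\(k(\!(1/t)\!)\).
\end{Par}

\begin{Lemma}\label{brauer-properties}
Let \(\alpha\in\Br k(t)\) be tame.
\begin{enumerate}
\item If \(\alpha\) vanishes at infinity and \(\partial_\theta\alpha=0\) for all
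\(\theta\in\kb\), then \(\alpha=0\).
\item Let \(\varphi\in k(s)\) be nonconstant and let \(\sigma\in\PP^1(\kb)\). Then
\(\varphi^*\alpha\) is tame, and
\[
\partial_\sigma(\varphi^*\alpha)=e\cdot(\partial_{\varphi(\sigma)}\alpha)|_{\Gamma_\sigma}
\]
for a positive integer \(e\), which is \(1\) if \(\varphi\) is \'etale at \(\sigma\).
\item Let \(k\) be a global field and \(v\) a place. Then the image
\(\alpha_v\in\Br k_v(t)\) is tame. Its residue at \(\theta\in\PP^1(\kb)\) is the pullback of
\(\partial_\theta\alpha\) to \(\Aut(\kb_v/k_v)_\theta\), and its other residues vanish.
\end{enumerate}
\end{Lemma}

\begin{proof}
Factorization into monic irreducible polynomials gives an isomorphism of
\(\Gamma\)-modules
\[
\ks(t)^\times\cong(\ks)^\times\times\bigoplus\nolimits_{\theta\in\kb}\ZZ.
\]
By Shapiro's Lemma, a class with no residues on \(\kb\) thus comes from \(\Br k\). The
map \(\Br k\to\Br k(\!(1/t)\!)\) is injective, and (i) follows. For (ii), the restriction
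of \(\ord_\sigma\) along \(\varphi\) is \(e\cdot\ord_{\varphi(\sigma)}\), where \(e\) is the
ramification index. For (iii), the extension \(k_v/k\) is separable, so an irreducible
polynomial over \(\ks\) remains irreducible over \(k_v^{\mathrm{s}}\). Hence
\(\ord_\theta\) on \(k_v^{\mathrm{s}}(t)\) restricts to \(\ord_\theta\) on \(\ks(t)\) when
\(\theta\in\PP^1(\kb)\), and it restricts to zero otherwise.
\end{proof}

Tameness can be tested locally:

\begin{Lemma}\label{brauer-tame}
If \(\alpha\in\Br k(t)\) is split by the completion of \(\ks(t)\) at every closed point
of \(\PP^1_{\ks}\), then \(\alpha\) is tame.
\end{Lemma}

\begin{proof}
Choose a sheaf of maximal orders on \(\PP^1_{\ks}\) in an algebra representing
\(\alpha\) over \(\ks(t)\). Its completions are maximal orders in matrix algebras, so it
is an Azumaya algebra. The Brauer group of \(\PP^1\) over a separably closed field is
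zero by \cite[Corollaire 5.8]{Grothendieck}.
\end{proof}

\begin{Theorem}\label{brauer-split}
Assume that \(k\) is infinite, and let \(\alpha\in\Br k(t)\) be a tame class which is
killed by \(p^r\) and vanishes at infinity. Then \(\varphi^*\alpha=0\) for a composite
\(\varphi\) of \(r\) affine polynomials. When \(r=1\), one may take
\(\deg\varphi=p^{\#Z}\), where \(Z:=\{\theta\in\kb:\partial_\theta\alpha\neq0\}\).
\end{Theorem}

\begin{proof}
Proceed by induction on \(r\), assuming only that \(p^r\) kills the residues of
\(\alpha\). The case \(r=0\) is \parref{brauer-properties}(i). For \(r\geq1\), apply
\parref{affine-main} to the characters \(\chi_\theta:=p^{r-1}\partial_\theta\alpha\) with
\(\theta\in Z\), to obtain an affine polynomial \(\varphi_1\). By
\parref{brauer-properties}(ii), the class \(\varphi_1^*\alpha\) is tame and its residues
are killed by \(p^{r-1}\). It vanishes at infinity since \(\varphi_1(\infty)=\infty\), so
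the induction hypothesis applies to it.
\end{proof}

\section{Unirationality}\label{section-uni}
Let \(\pi\colon X\to\PP^n\) be as in Theorem \parref{theorem-severi-brauer}, let
\(\alpha\in\Br k(\PP^n)\) be the class of its generic fibre, and let \(x\in X(k)\). To
apply \parref{brauer-split}, the class \(\alpha\) will be restricted to a rational curve in
\(\PP^n\) which lifts formally to \(X\) through \(x\). The first statement provides such
curves, even when \(\pi\) is not smooth at \(x\). Choose affine coordinates on \(\PP^n\)
centred at \(\pi(x)\).

\begin{Lemma}\label{uni-arcs}
There exist an integer \(m\geq1\) and a tuple \(\psi_0\in(u\,k[u])^n\) of polynomials of
degree less than \(m\) with the following property: for any field \(K\supseteq k\), every
\(\psi\in K[\![u]\!]^n\) congruent to \(\psi_0\) modulo \(u^m\) lifts to an arc
\(\Spec K[\![u]\!]\to X\) centred at \(x\). If \(\pi\) is smooth at \(x\), then one may take
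\(m=1\) and \(\psi_0=0\).
\end{Lemma}

\begin{proof}
In \'etale coordinates \(z_1,\ldots,z_d\) on \(X\) centred at \(x\), the morphism \(\pi\)
is given by \(n\) power series. Since \(\pi\) is generically smooth, some \(n\times n\)
minor \(\Delta\) of their Jacobian matrix is nonzero. Choose \(z(u)\in(u\,k[u])^d\) such
that \(\Delta(z(u))\) is nonzero, say of order \(e\). By Newton's form of Hensel's Lemma,
any \(\psi\in K[\![u]\!]^n\) congruent to \(\pi(z(u))\) modulo \(u^{2e+1}\) equals
\(\pi(z'(u))\) for some \(z'\equiv z\) modulo \(u^{e+1}\). Take \(m:=2e+1\), and let
\(\psi_0\) be the truncation of \(\pi(z(u))\). If \(\pi\) is smooth at \(x\), then \(\Delta\)
can be chosen to be a unit, and \(e=0\).
\end{proof}

\begin{Lemma}\label{uni-tame}
Let \(K\supseteq k\) be a field, and let \(\psi\colon\PP^1_K\to\PP^n\) be a \(k\)-morphism
which sends the generic point to the generic point. Assume that \(\psi\) lifts to \(X\) over
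\(\Spec K[\![u]\!]\), and that it sends every closed point other than \(u=0\) to a point of
codimension at most \(1\). Then \(\psi^*\alpha\in\Br K(u)\) is tame and is split by
\(K(\!(u)\!)\).
\end{Lemma}

\begin{proof}
A Severi--Brauer variety with a rational point is split, which gives the second assertion.
For the first, let \(R\) be the completed local ring of \(\PP^1_{K^{\mathrm{s}}}\) at a closed
point other than \(u=0\). The pullback to \(R\) of the smooth locus of \(\pi\) is a smooth
\(R\)-scheme with nonempty closed fibre. As \(R\) is complete with separably closed residue
field, this scheme has a section. Thus the fraction field of \(R\) splits \(\psi^*\alpha\), and
\parref{brauer-tame} applies.
\end{proof}

\begin{Par}[Proof of Theorem \ref{theorem-severi-brauer}]\label{uni-proof}
Let \(w=(w_1,\ldots,w_n)\) be indeterminates, and let \(K\) be the infinite field \(k(w)\).
With the notation of \parref{uni-arcs}, define \(\psi\colon\PP^1_K\to\PP^n\) by
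\[
\psi(u):=\psi_0(u)+u^mw.
\]
The map \((u,w)\mapsto(u,\psi)\) is an automorphism of \(\mathbf{G}_m\times\AAA^n\).
Hence \(K(u)\) is purely transcendental over \(k(\PP^n)\), and each closed point of
\(\PP^1_K\) other than \(0\) and \(\infty\) is sent to a point of codimension at most \(1\).
Since \(\deg\psi_0<m\), the point \(u=\infty\) is sent to the generic point of the hyperplane
at infinity. So \parref{uni-arcs} and \parref{uni-tame} show that \(\psi^*\alpha\) is tame, and
that it vanishes at infinity with respect to the coordinate \(1/u\).

By \parref{brauer-split}, there is a separable extension \(K(s)/K(u)\), given by
\(1/u=\varphi(s)\), which splits \(\psi^*\alpha\). The generic fibre of \(\pi\) becomes a
projective space over \(K(s)=k(w,s)\). The function field of this projective space is purely
transcendental over \(k\). It is separable over \(k(X)\), because \(K(s)\) is separable over
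\(k(\PP^n)\). \qed
\end{Par}

\begin{Par}[Conic bundles]\label{uni-conics}
From now on, \(p=2\) and \(\pi\colon X\to\PP^1\) is a conic bundle, so that \(2\alpha=0\). By
Tsen's Theorem, \(\pi\) has a section over \(\kb\). Since \(X\) is smooth, \(\pi\) is smooth along
that section. So the smooth locus of \(\pi\) surjects onto \(\PP^1\), and every singular
geometric fibre is a pair of distinct lines. In particular, \parref{uni-proof} applies, and gives
the first assertion of Theorem \parref{theorem-unirational}. Note also that \(\alpha\) comes from
an Azumaya algebra wherever the fibres are smooth.
\end{Par}

\begin{Lemma}\label{uni-lift}
Let \(\rho\in k(s)\) be nonconstant with \(\rho^*\alpha=0\). Assume that the restriction of
\(\rho\) to \(\Spec k[\![1/s]\!]\) lifts to an arc in \(X\) centred at \(x\). Then
\(\rho=\pi\circ f\) for a morphism \(f\colon\PP^1\to X\) with \(f(\infty)=x\).
\end{Lemma}

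\begin{proof}
The pullback along \(\rho\) of the generic fibre of \(\pi\) is a projective line over \(k(s)\).
Its \(k(\!(1/s)\!)\)-points whose image in \(X\) specializes to \(x\) form a nonempty open set for
the \(1/s\)-adic topology. This set contains a \(k(s)\)-point, which extends to the desired
morphism.
\end{proof}

The next statement completes the proof of Theorem \parref{theorem-unirational}:

\begin{Proposition}\label{uni-surfaces}
Assume that \(k\) is infinite. Then every \(x\in X(k)\) is \(R\)-equivalent to a point on a smooth
fibre. If \(\pi\) is smooth at \(x\), then there is a separable dominant map
\(\PP^2\dashrightarrow X\) of degree dividing \(2^\delta\).
\end{Proposition}

\begin{proof}
Apply \parref{uni-arcs} and \parref{uni-tame} with \(K=k\) and \(\psi:=\psi_0+u^m\). Then
\parref{brauer-split} gives an affine polynomial \(\varphi\) such that
\(\rho(s):=\psi(1/\varphi(s))\) satisfies the hypotheses of \parref{uni-lift}. All but finitely
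many rational points of the resulting curve \(f\) lie on smooth fibres, and this gives the first
assertion.

If \(\pi\) is smooth at \(x\), then take \(\psi=u\). By \parref{brauer-residues} and
\parref{uni-conics}, the class \(\alpha\) has at most \(\delta\) nonzero residues, so \(\rho\) is
separable of degree dividing \(2^\delta\). The base change of \(X\) along \(\rho\) is birational to
\(\PP^1\times\PP^1\), which gives the second assertion.
\end{proof}

\section{Approximation}\label{section-approx}
In this last Section, \(k\) is a global field of characteristic \(2\). The rational curves needed for
Theorem \parref{theorem-approximation} are built from a composite of two covers of \(\PP^1\). The first,
found in \parref{approx-global}, approximates curves defined over finitely many completions, and it splits
\(\alpha\) over those completions. The second is the affine polynomial of \parref{affine-local}, which
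splits \(\alpha\) over \(k\) while keeping the chosen local points in its image.

\begin{Par}[\(R\)-equivalence over local fields]\label{approx-cited}
Let \(Y\) be a smooth projective separably rationally connected variety over a nonarchimedean local field
\(F\). The following three results will be used:
\begin{enumerate}
\item The \(R\)-equivalence classes in \(Y(F)\) are open and finite in number
\cite[Corollary 1.5]{Kollar:Local}.
\item If \(y,y'\in Y(F)\) are \(R\)-equivalent, then there is a morphism \(f\colon\PP^1_F\to Y\) with
\(f(\infty)=y\), \(f(0)=y'\), and \(f^*\mathcal{T}_Y\) ample. This is \cite[Theorem 23]{Kollar:Specialization},
applied to \(Y\times\PP^1\) when \(Y\) is a surface.
\item If \(Y\) has a smooth projective separably rationally connected reduction, and the residue field of
\(F\) is large in terms of the degree and dimension of \(Y\), then \(Y(F)\) is a single \(R\)-equivalence
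class \cite[Theorem 8]{KS}.
\end{enumerate}
A conic bundle is geometrically rational, and its reductions at almost all places are again conic bundles. So
(i) and (ii) apply to \(X\) over every \(k_v\), and (iii) applies for all but finitely many \(v\).
\end{Par}

\begin{Par}[Setting]\label{approx-setting}
Fix \(x\in X(k)\), a finite set \(S\) of places, and, for each \(v\in S\), a nonempty open subset \(U_v\) of
the \(R\)-equivalence class of \(x\) in \(X(k_v)\). The task is to find a point of \(X(k)\) which is
\(R\)-equivalent to \(x\) and lies in every \(U_v\).

By \parref{uni-surfaces}, assume that \(x\) lies on a smooth fibre, and choose the coordinate \(t\) so that
\(\pi(x)=\infty\). Let \(Z\subset\kb\) be the set of points with singular fibre. By \parref{uni-arcs},
\parref{uni-tame}, and \parref{uni-conics}, the class \(\alpha\) is tame, vanishes at infinity, and has no
residues outside \(Z\). Each \(U_v\) is open in \(X(k_v)\), hence Zariski dense, so it may be shrunk to avoid
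the fibres over \(Z\cup\{\infty\}\). Then \(\pi(U_v)\) is open in \(k_v\). Choose \(x_v\in U_v\).
\end{Par}

\begin{Lemma}\label{approx-local}
There exist an integer \(d\geq1\) and, for each \(v\in S\), a function \(\psi_v\in k_v(u)\) of degree \(d\)
which is \'etale over \(Z\) and satisfies
\[
\psi_v(\infty)=\infty,\qquad \psi_v(0)=\pi(x_v),\qquad\text{and}\qquad\psi_v^*\alpha_v=0.
\]
\end{Lemma}

\begin{proof}
Use \parref{approx-cited}(ii) to join \(x\) to \(x_v\) by a morphism \(f_v\) with \(f_v^*\mathcal{T}_X\)
ample. The degree \(d_v\) of \(\pi\circ f_v\) is positive, since \(\pi(x_v)\neq\infty\). Set
\(d:=3\prod_{v\in S}d_v\) and precompose \(f_v\) with \(u\mapsto u^{d/d_v}\). Now \(\pi\circ f_v\) has degree
\(d\), and each line bundle summand of \(f_v^*\mathcal{T}_X\) has degree at least \(3\).

Consider the \(k_v\)-scheme of morphisms \(f\colon\PP^1\to X\) such that \(f(\infty)=x\), \(f(0)=x_v\), and
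\(\HH^1(\PP^1,f^*\mathcal{T}_X(-4))=0\). It is smooth; let \(M\) be its connected component through \(f_v\).
For each \(u\neq0,\infty\), the obstruction to deforming \(f\) with prescribed values at \(0\) and \(\infty\)
and prescribed first-order jet at \(u\) lies in this vanishing cohomology group. Therefore the morphism
\[
M\times\mathbf{G}_m\to TX,\qquad (f,u)\mapsto df_u(\partial/\partial u),
\]
to the \(4\)-dimensional total space of the tangent bundle is smooth.

Let \(W\subset TX\) be the set of tangent vectors which are based on a singular fibre and are killed by
\(d\pi\). By \parref{uni-conics}, \(d\pi\) vanishes at only finitely many points, so \(\dim W\leq2\). The
preimage of \(W\) thus has codimension at least \(2\) in \(M\times\mathbf{G}_m\), and it cannot dominate \(M\).
Since \(M\) is smooth and connected with a \(k_v\)-point, \(M(k_v)\) is Zariski dense. So some
\(f\in M(k_v)\) has no tangent vector in \(W\) along \(\mathbf{G}_m\). As \(0\) and \(\infty\) are not sent to
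\(Z\), the function \(\psi_v:=\pi\circ f\) is \'etale over \(Z\). It splits \(\alpha_v\) because it lifts
to \(X\).
\end{proof}

\begin{Lemma}\label{approx-global}
There exists a nonconstant \(\psi\in k(u)\) with \(\psi(\infty)=\infty\) such that, for every \(v\in S\),
\[
\psi(0)\in\pi(U_v)\qquad\text{and}\qquad\psi^*\alpha_v=0.
\]
\end{Lemma}

\begin{proof}
Write \(\psi_v=A_v/B_v\), with \(A_v\) monic of degree \(d\), and \(B_v\) of smaller degree and coprime to
\(A_v\). By weak approximation, choose \(A,B\in k[u]\) of the same shape, with coefficients close to those of
\(A_v,B_v\) at each \(v\in S\), and set \(\psi:=A/B\). Then \(\psi(\infty)=\infty\) and
\(\psi(0)\in\pi(U_v)\).

Fix \(v\in S\) and \(\theta\in Z\), and put \(F:=k_v(\theta)\). Since \(\psi_v\) is \'etale over \(\theta\), the
monic polynomial \(A_v-\theta B_v\) is separable. When the approximation is close enough, Krasner's Lemma gives
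an isomorphism of \(F\)-algebras
\[
F[u]/(A-\theta B)\cong F[u]/(A_v-\theta B_v).
\]
Since \(\psi_v^*\alpha_v=0\), the case \(e=1\) of \parref{brauer-properties}(ii) shows that the character
\(\partial_\theta\alpha_v\) is split by each field factor of the algebra on the right. The same then holds on the
left, so \(\psi^*\alpha_v\) has no residue at any point above \(\theta\). It has none elsewhere by
\parref{brauer-properties}(ii) and (iii), and it vanishes at infinity. Thus it is zero by
\parref{brauer-properties}(i).
\end{proof}

\begin{Par}[Proof of Theorem \ref{theorem-approximation}]\label{approx-proof}
Let \(\psi\) be as in \parref{approx-global}, and set \(\beta:=\psi^*\alpha\). This class is tame, is killed by
\(2\), and vanishes at infinity. For \(v\in S\) one has \(\beta_v=0\), so \parref{brauer-properties}(iii) shows
that each residue \(\partial_\theta\beta\) vanishes on \(D^v_\theta\). Apply \parref{affine-local} to the nonzero
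residues of \(\beta\). This gives an affine polynomial \(\varphi\in k[s]\) with a root \(s_v\in k_v\) for each
\(v\in S\), and \(\varphi^*\beta=0\) by \parref{brauer-properties}(i) and (ii). The composite
\(\rho:=\psi\circ\varphi\) therefore satisfies
\[
\rho^*\alpha=0,\qquad\rho(\infty)=\infty,\qquad\text{and}\qquad\rho(s_v)=\psi(0)\in\pi(U_v).
\]
Since \(\pi\) is smooth at \(x\), \parref{uni-lift} lifts \(\rho\) to a morphism \(f\colon\PP^1\to X\) over \(k\)
with \(f(\infty)=x\).

Choose \(c\in k\) so close to each \(s_v\) that \(\tau:=\rho(c)\) lies in every \(\pi(U_v)\). The fibre
\(X_\tau\) is a smooth conic containing the rational point \(f(c)\), so it is a projective line over \(k\). Each
\(X_\tau(k_v)\) meets \(U_v\), so weak approximation on \(X_\tau\) gives a point \(y\in X_\tau(k)\) lying in every
\(U_v\). It is joined to \(f(c)\) by \(X_\tau\), and \(f(c)\) is joined to \(x\) by \(f\). This accomplishes the
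task of \parref{approx-setting}, and proves the density statement.

Finally, by \parref{approx-cited}(i) and (iii), the products of local \(R\)-equivalence classes partition
\(\prod_vX(k_v)\) into finitely many open sets. By the density statement, the closure of \(X(k)\) is the union
of those which contain a rational point, and this gives (i). For (ii), take \(S_0\) to be the finite set of places
at which \(X(k_v)\) has more than one class. \qed
\end{Par}

\begin{thebibliography}{BMS14}

\bibitem[AW26]{AW}
N.~Achenjang and K.~Woo, \emph{Prime values of linear forms and a quadratic form: one proof and two
arithmetic applications}, preprint, arXiv:2611.16062 (2026).

\bibitem[Bou24]{Boughattas}
E.~Boughattas, \emph{Unirationality and \(R\)-equivalence for conic bundles over quasi-finite fields},
preprint, arXiv:2410.19686 (2024).

\bibitem[BMS14]{BMS}
T.~D. Browning, L.~Matthiesen, and A.~N. Skorobogatov, \emph{Rational points on pencils of conics and
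quadrics with many degenerate fibers}, Ann. of Math. (2) \textbf{180} (2014), 381--402.

\bibitem[CTS82]{CTS}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Sur le principe de Hasse et l'approximation faible, et sur
une hypoth\`ese de Schinzel}, Acta Arith. \textbf{41} (1982), 33--53.

\bibitem[DJR26]{DJR}
J.~Diller, L.~Ji, and E.~Riedl, \emph{Nonexistence of degree two rational multisections of conic bundles over
the plane}, preprint, arXiv:2609.00185 (2026).

\bibitem[Gro68]{Grothendieck}
A.~Grothendieck, \emph{Le groupe de Brauer III}, Dix expos\'es sur la cohomologie des sch\'emas,
North-Holland, 1968, pp.~88--188.

\bibitem[Isk79]{Iskovskikh}
V.~A. Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser.
Mat. \textbf{43} (1979), 19--43.

\bibitem[Kol99]{Kollar:Local}
J.~Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. (2) \textbf{150} (1999),
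357--367.

\bibitem[Kol04]{Kollar:Specialization}
J.~Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem[KM17]{KM}
J.~Koll\'ar and M.~Mella, \emph{Quadratic families of elliptic curves and unirationality of degree 1 conic
bundles}, Amer. J. Math. \textbf{139} (2017), 915--936.

\bibitem[KS03]{KS}
J.~Koll\'ar and E.~Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J.
\textbf{120} (2003), 251--267.

\bibitem[Mes96]{Mestre}
J.-F. Mestre, \emph{Annulation, par changement de variable, d'\'el\'ements de \(\Br_2(k(x))\), o\`u \(k\) est un
corps fini}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{322} (1996).

\bibitem[Ore33]{Ore}
O.~Ore, \emph{On a special class of polynomials}, Trans. Amer. Math. Soc. \textbf{35} (1933), 559--584.

\bibitem[Ser79]{Serre}
J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics, vol.~67, Springer, 1979.

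\bibitem[Yan85]{Yan85}
V.~I. Yanchevski\u{\i}, \emph{\(K\)-unirationality of conic bundles and splitting fields of simple central
algebras}, Dokl. Akad. Nauk BSSR \textbf{29} (1985), 1061--1064.

\bibitem[Yan92]{Yan92}
V.~I. Yanchevski\u{\i}, \emph{\(K\)-unirationality of conic bundles over large arithmetic fields},
Ast\'erisque \textbf{209} (1992), 311--320.

\end{thebibliography}
\end{document}
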